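\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,titlesec,enumitem}
\usepackage[margin=1in]{geometry}
\titleformat{\section}[runin]{\normalfont\bfseries}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}
\setlist{nosep}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}

\title{Speed of adoption fronts:\\ The second-order Brunet--Derrida correction in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much slower does a random front move than its deterministic limit? We study this question for the discrete Bass model without external influences, that is, the SI epidemic, on the lattice $\Z^d$ with $N$ individuals at each site. For $d=1$, Brunet, Derrida, Mueller, and Munier predicted that the loss of speed is an explicit constant divided by $(\log N+3\log\log N)^2$. We prove this prediction with an error of $O(\log^{-3}N)$. We also determine the speed along a coordinate axis for every $d\ge2$, with the same error. The leading correction keeps its one-dimensional form. The second-order correction does not: the coefficient $3$ is replaced by $3(d+1)/2$.
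\end{abstract}

\section{Introduction.}

The Bass model~\cite{Bass} describes the adoption of a new product by a deterministic ODE. Behind it lies a stochastic model for the individual consumers, the {\em discrete Bass model}, and in one large well-mixed community the two agree~\cite{Niu}. Fibich and Golan~\cite{FG} developed a way to analyze the discrete model on other networks. They wrote down its linear {\em master equations}, and they compared networks through the {\em dominance principle} of~\cite{FLY} and through the distributions of the times between adoptions. Their subject was heterogeneity among consumers.

We study a different problem for the same model. Place a community of $N$ individuals at each site of $\Z^d$, and let the product spread by word of mouth within and between neighboring communities. The deterministic limit is an equation of Fisher--KPP type, whose fronts move at an explicit speed $v_*$. The stochastic front has a speed $v_N<v_*$. Brunet and Derrida~\cite{BD} discovered that for fronts of this type the gap closes very slowly, like $\log^{-2}N$. Brunet, Derrida, Mueller, and Munier~\cite{BDMM} refined the prediction to
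\begin{equation}\label{eq:BDMM}
v_*-v_N\approx\frac{\kappa}{(\log N+3\log\log N)^2},\qquad d=1,
\end{equation}
where $\kappa$ is determined by the linearized equation. See~\cite{Panja} for the physical background.

The rigorous results are of two kinds.
\begin{enumerate}
\item {\em Global selection.} Here the total population, or its width, is capped. B\'erard and Gou\'er\'e~\cite{BG} proved the leading term of~\eqref{eq:BDMM} for branching random walks with $N$ particles, and Pain~\cite{Pain} proved its analogue for a population of fixed width. Berestycki, Berestycki, and Schweinsberg~\cite{BBS} obtained the scale $\log N+3\log\log N$ for branching Brownian motion with absorption. Maillard~\cite{Maillard} derived the refined motion, including fluctuations, of branching Brownian motion with $N$ particles on the time scale $\log^3N$. In the multidimensional models of~\cite{BZ}, the selection is still global.
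\item {\em Local saturation.} Here, as in an epidemic, only the local density is capped. Mueller, Mytnik, and Quastel~\cite{MMQ} proved the leading term for the noisy Fisher--KPP equation on the line. Their error is $O(\log\log N/\log^3N)$, which is exactly the size of the refinement in~\eqref{eq:BDMM}.
\end{enumerate}
For lattice growth, the deterministic speed is also known to be asymptotically correct along the axis and the diagonal when the {\em dimension} tends to infinity~\cite{AT,Mart18}. That is a different limit.

As far as we know, the coefficient $3$ has not been established for a model with local saturation, and for such models even the leading term is unproved when $d\ge2$. The difficulty for $d\geq 2$ is that the front is unbounded sideways. Rare forward fluctuations then occur somewhere all the time, and it is not clear how many of them help the front.

{\em This paper proves~\eqref{eq:BDMM} for the discrete Bass model and finds its form in every dimension:}
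\begin{equation}\label{eq:intro}
v_*-v_N=\frac{\kappa}{\big(\log N+\frac{3(d+1)}2\log\log N\big)^2}+O\Big(\frac1{\log^3N}\Big),\qquad d\ge1 .
\end{equation}

{\em The method} counts chains of influence, whose expected number obeys the master equations of~\cite{FG} without their pair terms. We solve this system exactly in a moving frame, and bound the effect of saturation from both sides. Several ingredients come from the work above. Sine-shaped weights in a strip appear in~\cite{BD,BBS}, comparison with a killed branching walk in~\cite{BG}, and a barrier that responds to fluctuations in~\cite{Maillard}. Our blocked particles are a version of the contested particles of Martinsson~\cite{Mart16}. The two new steps are a count of paths that is truncated by the number of individuals available to them (Lemma~\ref{lem:saturation}), and a fractional-moment bound on collisions (Lemma~\ref{lem:blocking}).

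Section~\ref{sec:model} defines the model. Section~\ref{sec:tools} develops the tools. Section~\ref{sec:speed} states the theorem and proves the upper bound (Section~\ref{sec:upper}) and the lower bound (Section~\ref{sec:lower}). Section~\ref{sec:scope} lists what remains open. The longer computations are in the appendices.

\subsection{Overall picture.}
\begin{enumerate}
\item The front is carried by the rare adopters that lie up to $O(\log N)$ sites ahead of the saturated communities.
\item These adopters renew the front on the time scale $\log^3N$. This gives the coefficient $3$.
\item During that time their influence diffuses sideways over a distance $\log^{3/2}N$. Each transverse dimension therefore adds $3/2$ to the coefficient.
\item Fluctuations that are farther apart than this affect the speed only at the order $\log^{-3}N$.
\end{enumerate}

\section{The discrete Bass model on a lattice of communities.}\label{sec:model}

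Fix $d\ge1$, and let $\U=\{0,\pm e_1,\dots,\pm e_d\}$. Each site $x\in\Z^d$ holds a community of $N$ individuals. For $u\in\U$, an adopter $\bi$ in community $x$ converts a nonadopter $\bj$ in community $x+u$ at the rate $q_{\bi,\bj}=1/N$. There are no other influences, and adopters never revert. At $t=0$ there is one adopter, in community $0$. The position and the speed of the front are
\[
R(t)=\max\{x_1:\text{ community $x$ has an adopter at time }t\},\qquad v_N=\lim_{t\to\infty}\frac{R(t)}t .
\]
The model is first-passage percolation with exponential weights, so the limit exists almost surely by the usual subadditivity argument~\cite{ADH}. Our proofs bound the upper and lower limits directly.

\subsection{Compartmental limit.}
As $N\to\infty$, the fraction $f_x$ of adopters in community $x$ obeys $f_x'=(1-f_x)\sum_{u\in\U}f_{x+u}$. The associated linear spreading speed is
\[
v_*=\min_{\zeta>0}\frac{\Lambda(\zeta)}\zeta,\qquad \Lambda(\zeta)=2\cosh\zeta+2d-1 .
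\]
We denote the minimizer by $\theta$, so that
\begin{equation}\label{eq:theta}
\Lambda(\theta)=\theta v_*,\qquad \Lambda'(\theta)=2\sinh\theta=v_* .
\end{equation}
We also set
\begin{equation}\label{eq:vl}
v(\ell)=v_*-\frac{\pi^2\cosh\theta}{\theta\,\ell^2},\qquad
\ell_N=\frac1\theta\Big(\log N+\frac{3(d+1)}2\log\log N\Big).
\end{equation}
The letter $C$ denotes positive constants that depend only on $d$ and may change from line to line. We write $f\asymp g$ if $g/C\le f\le Cg$.

\subsection{Chains and the dominance principle.}
For every ordered pair $(\bi,\bj)$ in equal or adjacent communities, draw {\em arrows} from $\bi$ to $\bj$ at the times of an independent Poisson process of rate $1/N$. We allow $\bi=\bj$, which has no effect on adoption. A {\em chain} starts at some individual and time and moves forward in time. It may either follow or ignore each arrow that leaves its current individual. The adopters at time $t$ are exactly the endpoints of the chains that start at the initial adopter.

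It follows that discarding adopters or ignoring arrows can only delay adoption. This is the form of the dominance principle~\cite{FLY,FG} that we use.

\section{Analytic tools.}\label{sec:tools}

\subsection{Master equations.}
Let $[I^{\bj}]$ be the probability that $\bj$ is an adopter, and $[I^{\bi},I^{\bj}]$ the probability that both $\bi$ and $\bj$ are. The first master equation of~\cite{FG}, written for adopters, is
\[
\frac d{dt}[I^{\bj}]=\sum_{\bi}q_{\bi,\bj}\big([I^{\bi}]-[I^{\bi},I^{\bj}]\big).
\]
Dropping the pair terms and summing over each community gives the closed system
\begin{equation}\label{eq:linear}
\frac{d}{dt}n_x=\sum_{u\in\U}n_{x+u}.
\end{equation}
Its solution is the expected number of chains that end in community $x$. Indeed, the expected number of chains that follow arrows in prescribed directions at times $dt_1,\dots,dt_n$ is $dt_1\cdots dt_n$.

We need~\eqref{eq:linear} with absorbing boundaries in a frame that moves at a speed $v$. Let $X(t)$ be the community of a chain, and let $Y(t)=Y(0)+X_1(t)-X_1(0)-vt$ be its {\em height}. Let $\Prob^*$ be the law under which $X$ jumps by $u\in\U$ at the rate $e^{\theta u_1}$. Comparing path densities and using~\eqref{eq:theta} gives the many-to-one formula (see, e.g.,~\cite{HR})
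\begin{equation}\label{eq:manytoone}
\E\sum_{\text{chains stopped at }\tau}\Phi=\E^*\big[e^{g\tau-\theta(Y(\tau)-Y(0))}\,\Phi\,;\ \tau<\infty\big],\qquad g=\theta(v_*-v).
\end{equation}
Here $\tau$ is a stopping time of the path $X$, and $\Phi$ is a nonnegative or integrable function of the stopped path. Under $\Prob^*$ the coordinates of $X$ are independent, and $X_1(t)-v_*t$ is a martingale.

\subsection{Traveling modes.}
In the moving frame, system~\eqref{eq:linear} acts on functions of the height through
\[
\mathcal AF(y)=F(y+1)+F(y-1)+(2d-1)F(y)-vF'(y).
\]
This operator has explicit eigenfunctions that vanish at the two ends of a wide strip. Let $\gamma=2\pi^2\cosh\theta$.

\begin{lemma}\label{lem:modes}
Fix $a,b,c\ge0$. Let $W\to\infty$, $v=v(W+c)$, and $w=W+a+b$. There are
\[
\vartheta=\theta+O(W^{-2}),\qquad G_{a,b}=\gamma(a+b-c)W^{-3}+O(W^{-4}),
\]
such that $F_{a,b}(y)=\frac w\pi e^{\vartheta y}\sin\frac{\pi(y+a)}w$ satisfies $\mathcal AF_{a,b}=G_{a,b}F_{a,b}$. Moreover,
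\begin{equation}\label{eq:size}
F_{a,b}(y)\asymp e^{\theta y}\min(y+a,\,W+b-y),\qquad -a\le y\le W+b .
\end{equation}
If $\tau$ is a bounded stopping time that does not exceed the exit time of $Y$ from $[0,W]$, then
\begin{equation}\label{eq:dynkin}
\E\sum_{\text{\rm chains stopped at }\tau}e^{-G_{a,b}\tau}F_{a,b}(Y(\tau))=F_{a,b}(Y(0)).
\end{equation}
\end{lemma}
\begin{proof}
See~\ref{app:modes}.
\end{proof}

Heights at exit lie in $[-1,W+1]$. When $a,b\ge1$, the function $F_{a,b}$ is nonnegative there, and by Fatou's lemma~\eqref{eq:dynkin} holds with ``$\le$'' for unbounded $\tau$ as well.

We also need a pointwise bound. For $v=v(W)$, define
\begin{gather*}
H_t(y,y')=e^{gt}\,\Prob^*_y\big(Y\text{ stays in }[0,W]\text{ up to time }t,\ Y(t)=y'\big),\\
\delta(y)=2+\min(y,W-y),\qquad k(t)=\big(1+\min(t,W^2)\big)^{-3/2}.
\end{gather*}
Sums over heights always run over the relevant translate of $\Z$, intersected with $[0,W]$.

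\begin{lemma}\label{lem:kernel}
For large $W$, all $y,y'\in[0,W]$, and all $t\ge0$,
\begin{equation}\label{eq:kernel}
H_t(y,y')\le Ce^{Ct/W^3}\delta(y)\,\delta(y')\,k(t).
\end{equation}
If $t\le W^{7/4}$ and $|y-y'|>W/2$, then $H_t(y,y')\le Ce^{-W^{1/4}/C}$.
\end{lemma}
\begin{proof}
See~\ref{app:kernel}.
\end{proof}

\subsection{Times between adoptions.}
The last tool is a comparison of inter-adoption times, as in~\cite{FG}.

\begin{lemma}\label{lem:seed}
Let $M\le N/2$. The community of the initial adopter has at least $M$ adopters at time $t$ with probability at least $1-Me^{-t/2}$.
\end{lemma}
\begin{proof}
Ignore all arrows except those within this community. The times between adoptions are then independent exponentials with rates $n(N-n)/N\ge n/2$, for $n=1,\dots,M-1$. Their sum is stochastically smaller than a sum of independent exponentials with rates $n/2$. The latter has the law of the maximum of $M-1$ independent exponentials with rate $1/2$.
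\end{proof}

\section{Speed of the front.}\label{sec:speed}

\begin{theorem}\label{thm:main}
For every $d\ge1$, as $N\to\infty$,
\[
v_N=v_*-\frac{\pi^2\theta\cosh\theta}{\log^2N}+3(d+1)\,\pi^2\theta\cosh\theta\;\frac{\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big).
\]
Equivalently,~\eqref{eq:intro} holds with $\kappa=\pi^2\theta\cosh\theta$.
\end{theorem}
\begin{proof}
By~\eqref{eq:vl}, the claim is that $v_N=v(\ell_N)+O(\ell_N^{-3})$. This follows from Propositions~\ref{prop:upper} and~\ref{prop:lower} below.
\end{proof}

The constant $\kappa=\frac12\pi^2\theta\Lambda''(\theta)$ is the one predicted in~\cite{BD,BDMM}.

The following picture guides both proofs. By Lemma~\ref{lem:modes}, a strip of width $W$ sustains a front that moves at the speed $v(W+O(1))$. An adopter at the top of the strip sends about $e^{\theta W}$ chains to the bottom. They arrive over a time of order $W^3$, within a transverse distance of order $W^{3/2}$. In this region there is room for only about $N\cdot W^3\cdot W^{3(d-1)/2}$ different arrivals. Saturation thus sets in when
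\[
e^{\theta W}\asymp NW^{3(d+1)/2},\qquad\text{that is, when}\qquad W=\ell_N+O(1).
\]

\subsection{Upper bound.}\label{sec:upper}

Fix a constant $c>1$ with $c/(c-1)<e^{\theta/4}$. For a large integer $W$, let
\[
v=v(W+2c+1),\qquad F=F_{c,c},\qquad G=G_{c,c}.
\]
Since $\gamma>19$, Lemma~\ref{lem:modes} gives $G\le-4W^{-3}$ for large $W$. Since $\sin(z)/z$ decreases on $(0,\pi)$, the choice of $c$ gives, for large $W$,
\begin{equation}\label{eq:shift}
F(z-1)\le e^{-3\theta/4}F(z)\quad\text{on }(W,W+1],\qquad
F(z+1)\le e^{5\theta/4}F(z)\quad\text{on }(-1,0].
\end{equation}

We attach to each chain a {\em window} $(B,B+W]$, with $B\in\Z$, that follows its height $Y=X_1-vt$. Initially $B=-W$. Let $Z=Y-B$.
\begin{itemize}
\item When $Z$ exceeds $W$, we increase $B$ by one. This is an {\em up-move}. After it, $Z\in(W-1,W]$.
\item When $Z$ becomes nonpositive, we decrease $B$ by one. This is a {\em down-move}. After it, $Z\in(0,1]$.
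\end{itemize}
A {\em state} consists of an individual, a time, and a value of $B$ for which $Z\in(0,W]$. Its {\em value} is
\[
\V=e^{\theta B/2}F(Z).
\]
For a state $p$, let $\D_n(p)$ be the {\em set} of states that some chain from $p$ occupies just after its $n$th down-move, with no up-move before. Many chains can lead to the same state, and this is where saturation enters.

\begin{lemma}\label{lem:saturation}
For every $\eta>0$ there is a constant $C_\eta$ with the following property. If $N$ is large, $W=\lceil\ell_N+C_\eta\rceil$, and $p$ is a state with $Z\in(W-1,W]$, then
\[
\sum_{n\ge1}e^{-\theta n/2}\,\E|\D_n(p)|\le\eta\,e^{\theta W}.
\]
\end{lemma}
\begin{proof}
See~\ref{app:saturation}.
\end{proof}

\begin{proposition}\label{prop:upper}
For large $N$, almost surely, $\limsup_{t\to\infty}R(t)/t\le v(\ell_N)+C\ell_N^{-3}$.
\end{proposition}
\begin{proof}
The {\em children} of a state $p$ are the states that some chain from $p$ occupies just after its first up-move. A child is {\em direct} if such a chain makes no down-move before.

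We apply~\eqref{eq:dynkin} to $Z$, stopped at the first move. We have $G<0$, and $F\ge0$ at exit. At an up-move the factor $e^{\theta B/2}$ is multiplied by $e^{\theta/2}$, and by~\eqref{eq:shift} the factor $F$ is multiplied by at most $e^{-3\theta/4}$. Hence, for every state $p$,
\begin{equation}\label{eq:direct}
\E\sum_{\text{direct children of }p}\V\le e^{-\theta/4}\,\V(p).
\end{equation}

Now let $p$ have $Z\in(W-1,W]$ and window position $B$. By~\eqref{eq:size}, $\V(p)\asymp e^{\theta B/2}e^{\theta W}$. Every other child of $p$ is a direct child of a member of $\D_n(p)$ for some $n\ge1$, and such a member has value at most $Ce^{\theta(B-n)/2}$. Membership in $\D_n(p)$ is determined by the arrows up to the time of the state, and the later arrows are independent of these. Therefore~\eqref{eq:direct} and Lemma~\ref{lem:saturation} give
\[
\E\sum_{\text{children of }p}\V\le e^{-\theta/4}\V(p)+Ce^{\theta B/2}\sum_{n\ge1}e^{-\theta n/2}\,\E|\D_n(p)|\le\big(e^{-\theta/4}+C\eta\big)\V(p).
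\]
Fix $\eta$ so that $\rho=e^{-\theta/4}+C\eta<1$.

The initial state and all its descendants have $Z\in(W-1,W]$. By the same independence, the expected total value of the $m$th generation is at most $\rho^m$ times the initial value. The total value of all generations is thus finite almost surely, so $B$ is bounded above over all of them. Along any chain, $B$ increases only at up-moves, and the state after each up-move belongs to some generation. Since $Y\le B+W$, we obtain $\sup_t(R(t)-vt)<\infty$. Finally, $v=v(\ell_N+O(1))\le v(\ell_N)+C\ell_N^{-3}$.
\end{proof}

\subsection{Lower bound.}\label{sec:lower}

We now use a strip that is slightly narrower than $\ell_N$. Let $1\le s\le\log^2\ell_N$, and let $C_1,C_2\geq 1$ be constants to be chosen later. Set
\begin{equation}\label{eq:parameters}
M=\lceil e^{C_1s}\rceil,\quad W=\lfloor\ell_N-C_2s\rfloor,\quad v=v(W),\quad T=sW^3,\quad
\varepsilon=\frac{e^{\theta W}}{NW^{3(d+1)/2}} .
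\end{equation}
For large $N$ we have $W\sim\ell_N$, $M\le N/2$, and $\varepsilon\le Ce^{-\theta C_2s}$. The constants $C$ below do not depend on $s$, $C_1$, or $C_2$, although the meaning of ``large $N$'' may depend on $C_1$ and $C_2$. Since $s\ge1$, we absorb constant factors into $e^{Cs}$.

Consider the following {\em branching system}. Particles sit on individuals and do not move. For each $u\in\U$, a particle in community $x$ gives birth at rate $1$ to a child, which is placed on a uniformly chosen member of community $x+u$. Initially there are $M$ particles on distinct members of community $0$. The height of a particle in community $x$ at time $t$ is
\[
y_0+x_1-vt,\qquad y_0=W-1.
\]
A particle is removed when its height is nonpositive. A child that is born above height $W$ is an {\em escape}; it is recorded and removed at once. Lines of descent have the same intensity as chains, so~\eqref{eq:manytoone} and~\eqref{eq:dynkin} apply to them.

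\begin{lemma}\label{lem:moments}
There is a constant $K\ge2$, depending only on $d$, such that for large $N$ the number $Q$ of escapes during $(T,KT]$ satisfies
\[
\E Q\ge Me^{-Cs},\qquad {\rm Var}\,Q\le Me^{Cs}.
\]
\end{lemma}
\begin{proof}
See~\ref{app:moments}.
\end{proof}

Call a particle {\em blocked} if it is born on an individual on which another particle is present. Call it {\em tainted} if it or one of its ancestors is blocked. At any time, the untainted particles sit on distinct individuals. We can therefore generate their births by the arrows of the Bass model, and use independent clocks for the tainted particles. In this coupling, {\em if the initial particles sit on adopters, then so does every untainted particle.}

\begin{lemma}\label{lem:blocking}
Let $\alpha=1/(2d+2)$. For large $N$, the number $Q'$ of tainted escapes during $(T,KT]$ satisfies
\[
\E Q'\le M^2e^{Cs}\big(\varepsilon^\alpha+e^{-W^{1/4}/C}\big).
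\]
\end{lemma}
\begin{proof}
See~\ref{app:blocking}.
\end{proof}

\begin{lemma}\label{lem:stage}
There is a constant $C_3$ such that, for large $N$ and all $1\le s\le\log^2\ell_N$, the Bass model satisfies
\[
\Prob\Big(R(t)\ge v(\ell_N)\,t-C_3s^2\ \text{ for some }t\in\big[\tfrac12s\ell_N^3,\ 2Ks\ell_N^3\big)\Big)\ge1-e^{-s}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:seed}, with probability at least $1-e^{-s}/3$, community $0$ has $M$ adopters at the time $t_0=2(\log M+s+2)$. Start the branching system from them. By Lemmas~\ref{lem:moments} and~\ref{lem:blocking} and the inequalities of Chebyshev and Markov,
\[
\Prob(Q\le Q')\le\Prob\big(Q\le\tfrac12\E Q\big)+\Prob\big(Q'\ge\tfrac12\E Q\big)
\le\frac{e^{Cs}}M+Me^{Cs}\big(\varepsilon^\alpha+e^{-W^{1/4}/C}\big).
\]
Choose $C_1$ so that the first term is at most $e^{-s}/3$. Then choose $C_2$ so that the second term is at most $e^{-s}/3$ for large $N$. This is possible because $\varepsilon\le Ce^{-\theta C_2s}$ and $s\le\log^2\ell_N=o(W^{1/4})$.

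If $Q>Q'$, there is an untainted escape at some time $t\in(T,KT]$, and so $R(t_0+t)\ge v(W)t$. We have $v(\ell_N)-v(W)=O(s\ell_N^{-3})$, $t\le Ks\ell_N^3$, and $t_0=O(s)$. Hence $R(t_0+t)\ge v(\ell_N)(t_0+t)-C_3s^2$, and $t_0+t$ lies in the stated interval.
\end{proof}

\begin{proposition}\label{prop:lower}
For large $N$, almost surely, $\liminf_{t\to\infty}R(t)/t\ge v(\ell_N)-C\ell_N^{-3}$.
\end{proposition}
\begin{proof}
Let $s_j=(4K)^j$, and let $J$ be the largest index with $s_J\le\log^2\ell_N$. The intervals $I_j=[\frac12s_j\ell_N^3,\frac12s_{j+1}\ell_N^3)$ are consecutive. Let $\tau$ be the first time $t$ such that
\[
t\in I_j\quad\text{and}\quad R(t)\ge v(\ell_N)t-C_3s_j^2\qquad\text{for some }0\le j\le J.
\]
If there is no such time, let $\tau=\frac12s_{J+1}\ell_N^3$. Then $\tau$ is a bounded stopping time, and $\tau\ge\ell_N^3/2$. By Lemma~\ref{lem:stage}, it lies beyond $I_j$ with probability at most $e^{-s_j}$. Since $R\ge0$ and $s_J\ge\log^2\ell_N/(4K)$,
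\[
\E\big[v(\ell_N)\tau-R(\tau)\big]\le C_3+C_3\sum_{j=1}^Je^{-s_{j-1}}s_j^2+e^{-s_J}v_*s_{J+1}\ell_N^3\le C.
\]

At time $\tau$, keep one adopter with $x_1=R(\tau)$, discard the others, and repeat. This produces independent copies of the pair $(\tau,R(\tau))$. By the dominance principle, the original front is at least as advanced as the restarted one. The law of large numbers gives
\[
\liminf_{t\to\infty}\frac{R(t)}t\ge\frac{\E R(\tau)}{\E\tau}\ge v(\ell_N)-C\ell_N^{-3}.\qedhere
\]
\end{proof}

The two bounds show that {\bf a front in $d$ dimensions loses speed like a one-dimensional front with $N\log^{3(d-1)/2}N$ individuals per site}, once the constant $\kappa$ is matched.

\section{Open questions.}\label{sec:scope}

Theorem~\ref{thm:main} concerns the speed along a coordinate axis. We used this direction through the independence of the height and the transverse motion under $\Prob^*$. We expect the same coefficient in every direction, but we have not proved it. We also do not treat the noisy Fisher--KPP equation of~\cite{MMQ}, the constant in the $\log^{-3}N$ term, or the fluctuations of the front.

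\appendix
\renewcommand\thesection{Appendix~\Alph{section}}

\section{Proof of Lemma~\ref{lem:modes}.}\label{app:modes}

For complex $\zeta$ we have $\mathcal Ae^{\zeta y}=(\Lambda(\zeta)-v\zeta)e^{\zeta y}$. Let $\beta=\pi/w$, and define $\vartheta$ by
\[
2\sinh\vartheta\,\sin\beta=v\beta .
\]
Then $\Lambda(\zeta)-v\zeta$ is real at $\zeta=\vartheta+i\beta$. Hence $F_{a,b}$ is an eigenfunction, with eigenvalue
\[
G_{a,b}=\big(\Lambda(\vartheta)-v_*\vartheta\big)+(v_*-v)\vartheta-2\cosh\vartheta\,(1-\cos\beta).
\]
By~\eqref{eq:theta}, $\vartheta=\theta+O(W^{-2})$, and the first bracket is $O((\vartheta-\theta)^2)$. Therefore
\[
G_{a,b}=\pi^2\cosh\theta\,\big((W+c)^{-2}-(W+a+b)^{-2}\big)+O(W^{-4}),
\]
which is the stated expansion. Estimate~\eqref{eq:size} follows because $e^{(\vartheta-\theta)y}=1+O(1/W)$ on the strip.

The generator of $Y$ under $\Prob^*$ maps $e^{-\theta y}F(y)$ to $e^{-\theta y}(\mathcal AF-gF)(y)$. So $e^{(g-G_{a,b})t-\theta Y(t)}F_{a,b}(Y(t))$, stopped at the exit time, is a martingale. Optional stopping and~\eqref{eq:manytoone} give~\eqref{eq:dynkin}.

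\section{Proof of Lemma~\ref{lem:kernel}.}\label{app:kernel}

Let $\sigma$ be the exit time of $Y$ from $[0,W]$. We first show that
\begin{equation}\label{eq:survival}
e^{gt}\,\Prob^*_y(\sigma>t)\le Ce^{Ct/W^3}\delta(y)\big(1+\min(t,W^2)\big)^{-1/2}.
\end{equation}

Let $t\le W^2$. Then $gt\le C$, and on $[0,t]$ the process $Y-y$ differs by at most $C$ from the martingale $\xi(r)=X_1(r)-X_1(0)-v_*r$. For $1\le h\le\sqrt t$, stop $\xi$ when it leaves $[-h,\sqrt t]$. Its jumps have size one. By optional stopping for $\xi$ and $\xi^2$, it leaves through the top with probability at most $Ch/\sqrt t$, and the mean exit time is at most $Ch\sqrt t$. Hence $\xi$ stays above $-h$ up to time $t$ with probability at most $Ch/\sqrt t$. This bound is trivial for $h>\sqrt t$, and it also holds for $-\xi$. Applying it to the nearer boundary gives~\eqref{eq:survival}.

Let $t>W^2$, and put $r=t-W^2$. By the Markov property and the previous case,
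\[
e^{gt}\,\Prob^*_y(\sigma>t)\le\frac CW\,\E^*_y\big[e^{gr}\delta(Y(r));\,\sigma>r\big].
\]
Since $F_{2,2}(y)\asymp e^{\theta y}\delta(y)$ and $G_{2,2}\le CW^{-3}$, the last expectation is at most $Ce^{Cr/W^3}\delta(y)$ by~\eqref{eq:manytoone} and~\eqref{eq:dynkin}. This proves~\eqref{eq:survival}.

Now split $[0,t]$ into intervals of lengths $t_1,t_2,t_1$, where $t_2=\min(t/3,W^2)$. Then
\[
H_t(y,y')\le\Big(\sum_zH_{t_1}(y,z)\Big)\Big(\sup_{z,z'}H_{t_2}(z,z')\Big)\Big(\sum_{z'}H_{t_1}(z',y')\Big).
\]
The first factor is bounded by~\eqref{eq:survival}. So is the third, with $y$ replaced by $W-y'$, because $W-Y(t_1-\cdot)$ has increments with the same law as those of $Y$. Each coordinate of $X(t)-X(0)$ is a difference of independent Poisson variables with means $\asymp t$, so its largest atom is at most $C(1+t)^{-1/2}$. The middle factor is thus at most $C(1+t_2)^{-1/2}$. This proves~\eqref{eq:kernel}.

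The last claim is the Chernoff bound for $\xi(t)$, with an exponent equal to a small multiple of $W^{-3/4}$.

\section{Proof of Lemma~\ref{lem:saturation}.}\label{app:saturation}

Measure the time $t$ and the transverse coordinates $X_2,\dots,X_d$ from the state $p$, and let $B$ be its window position. Fix $n\geq 1$ and $m\ge1$. Call a state {\em near} if $t\le mW^3$ and $|X_i|\le mW^{3/2}$ for $2\le i\le d$. Call it {\em far} otherwise.

{\em Near states.} The $n$th down-move occurs in one of two ways.
\begin{enumerate}
\item The chain waits at an individual whose height reaches $B-n+1$. For each transverse position, there are at most $N(vmW^3+1)$ such pairs of an individual and a time.
\item The chain follows an arrow in direction $-e_1$ and lands at a height in $(B-n,B-n+1]$. For each time and transverse position, exactly one community has such a height, and it receives arrows in this direction at rate $N$.
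\end{enumerate}
We count all of these states, whether or not a chain reaches them. The expected number of near states in $\D_n(p)$ is therefore at most
\[
CN\,mW^3\,(mW^{3/2})^{d-1}=Cm^dNW^{3(d+1)/2}.
\]

{\em Far states.} Here we count chains. For $2\le i\le d$, multiplying $F$ by $\cosh(X_i/W^{3/2})$ changes the eigenvalue from $G$ to
\[
G+2\cosh(W^{-3/2})-2\le-2W^{-3}.
\]
Apply the corresponding version of~\eqref{eq:dynkin} between consecutive moves, and apply~\eqref{eq:shift} at each down-move. We have $F\le Ce^{\theta W}$ at $p$ and $F\ge1/C$ on $(0,1]$. Hence
\[
\E\sum e^{2t/W^3}\cosh(X_i/W^{3/2})\le Ce^{\theta W+5\theta n/4},
\]
where the sum runs over the chains from $p$ that are stopped at their $n$th down-move and have made no up-move. The same bound holds without the factor $\cosh$. By Markov's inequality, the expected number of far states in $\D_n(p)$ is at most $Ce^{\theta W+2\theta n-m}$.

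Take $m=m_0+2\theta n$ with $m_0\ge1$, and sum over $n$. This gives
\[
\sum_{n\ge1}e^{-\theta n/2}\,\E|\D_n(p)|\le Ce^{\theta W}\Big(m_0^d\,NW^{3(d+1)/2}e^{-\theta W}+e^{-m_0}\Big).
\]
By~\eqref{eq:vl}, $NW^{3(d+1)/2}e^{-\theta W}\le Ce^{-\theta C_\eta}$ for large $N$. Choose first $m_0$ and then $C_\eta$ large enough.

\section{Proof of Lemma~\ref{lem:moments}.}\label{app:moments}

The families of the $M$ initial particles are independent and identically distributed. It suffices to show that the number $Q_1$ of escapes during $(T,KT]$ in one family satisfies $\E Q_1\ge e^{-Cs}$ and $\E Q_1^2\le e^{Cs}$.

{\em First moment.} Let $\Sigma_t(F)$ be the expected sum of $F$ over the heights of the particles present at time $t$. Particles are removed at heights in $(-1,0]\cup(W,W+1]$. There $F_{0,0}\le0$ and $F_{1,1}\ge0$. By~\eqref{eq:dynkin},
\[
\Sigma_t(F_{0,0})\ge e^{G_{0,0}t}F_{0,0}(y_0),\qquad \Sigma_t(F_{1,1})\le e^{G_{1,1}t}F_{1,1}(y_0).
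\]
By~\eqref{eq:size}, both $F_{0,0}(y_0)$ and $F_{1,1}(y_0)$ are $\asymp e^{\theta W}$, and $F_{0,0}/C\le F_{0,3}\le CF_{1,1}$ on $[0,W]$.

The function $F_{0,3}$ is nonpositive at the lower removals, and it is at most $Ce^{\theta W}$ at the escapes. Also $G_{0,3}>0$. Applying~\eqref{eq:dynkin} between the times $T$ and $KT$ gives
\[
Ce^{\theta W}\,\E Q_1\ge e^{-G_{0,3}T}\Sigma_T(F_{0,3})-e^{-G_{0,3}KT}\Sigma_{KT}(F_{0,3}).
\]
By Lemma~\ref{lem:modes} with $c=0$, the quantities $W^3G_{0,0}$, $W^3G_{1,1}$, and $W^3G_{0,3}$ tend to $0$, $2\gamma$, and $3\gamma$. Hence, for large $W$,
\[
\E Q_1\ge C^{-1}e^{-4\gamma s}-Ce^{-\gamma Ks/2}.
\]
Here $C$ does not depend on $K$. We fix $K$ so large that the second term is at most half of the first for all $s\ge1$.

{\em Second moment.} Let $U(y)$ be the expected number of escapes within time $KT$ in the family of a particle at height $y$. We set $U=1$ above $W$, and $U=0$ at nonpositive heights. Applying~\eqref{eq:dynkin} to $F_{2,2}$ gives
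\begin{equation}\label{eq:U}
U(y)\le e^{Cs}e^{\theta(y-W)}\delta(y),\qquad -1\le y\le W+1 .
\end{equation}
In particular, $\E Q_1\le e^{Cs}$. By~\eqref{eq:manytoone}, the expected number of particles at height $y$ at time $t$ is at most $e^{\theta(y_0-y)}H_t(y_0,y)$. We classify each pair of distinct escapes by the birth at which their lines separate. By~\eqref{eq:kernel} and~\eqref{eq:U},
\begin{align*}
\E Q_1(Q_1-1)&\le2\int_0^{KT}\sum_ye^{\theta(y_0-y)}H_t(y_0,y)\,U(y)\sum_{u\in\U}U(y+u_1)\,dt\\
&\le e^{Cs}\int_0^{KT}k(t)\,dt\ \sup_{t}\sum_ye^{-\theta(W-y)}\delta(y)^3\le e^{Cs}.
\end{align*}
In the last step we used
\begin{equation}\label{eq:intk}
\int_0^{KT}k(t)\,dt\le2+Ks .
\end{equation}

\section{Proof of Lemma~\ref{lem:blocking}.}\label{app:blocking}

{\em The probability of a single collision.} Consider the family of one particle whose height is within $1$ of $y$. Consider also a community whose height, a time $r\le KT$ later, is within $1$ of $y'$. The transverse coordinates are independent of $Y$ under $\Prob^*$, and their largest joint atom is at most $C(1+r)^{-(d-1)/2}$. By~\eqref{eq:manytoone} and~\eqref{eq:kernel}, the expected number of members of the family in this community, divided by $N$, is at most
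\begin{equation}\label{eq:omega}
\omega(r,y,y')=\frac{e^{Cs}}N\,e^{\theta(y-y')}\delta(y)\,\delta(y')\,k(r)\,(1+r)^{-(d-1)/2}.
\end{equation}
A child from outside this family that is born in this community is placed uniformly. It is therefore blocked by the family with probability at most $\min(1,\omega)$. Define
\[
\Psi(y)=\int_0^{KT}\sum_{y'}H_r(y,y')\,\delta(y')\,\min\big(1,\omega(r,y,y')\big)\,dr .
\]

{\em Reduction to $\Psi$.} The line of a tainted escape contains a blocked birth. Let $y'$ be the height of the parent at that birth. By~\eqref{eq:U}, the newborn has on average at most $e^{Cs}e^{\theta(y'-W)}\delta(y')$ escapes in its family, independently of the individual on which it is placed. There are three cases.
\begin{enumerate}
\item The blocking particle descends from another initial particle. The weight $e^{\theta(y_0-y')}$ from~\eqref{eq:manytoone} cancels the exponential in~\eqref{eq:U}. The contribution to $\E Q'$ is at most $M^2e^{Cs}\Psi(y_0)$.
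\item The blocking particle is the parent, which has probability at most $1/N$. By~\eqref{eq:kernel} and~\eqref{eq:intk}, the contribution is at most $Me^{Cs}W^3/N$.
\item The lines of the blocking particle and of the parent separated at an earlier birth, at time $t$ and height $y$. After this birth the two branches are independent, and both start within $1$ of height $y$. For each such birth, we bound the probability that the side branch causes the blocking by $\min(1,\omega)$. The exponential weights again cancel, and the contribution is at most
\[
Me^{Cs}\int_0^{KT}\sum_yH_t(y_0,y)\sum_{\tilde y\in\{y-1,y,y+1\}\cap[0,W]}\Psi(\tilde y)\,dt .
\]
\end{enumerate}
We show below that
\begin{equation}\label{eq:Psi}
\Psi(y)\le e^{Cs}\Big(\varepsilon^\alpha e^{-\alpha\theta(W-y)}\delta(y)^2+e^{-W^{1/4}/C}\Big).
\end{equation}
The lemma follows by inserting~\eqref{eq:Psi} into cases 1 and 3, and using~\eqref{eq:kernel} and~\eqref{eq:intk}. Powers of $W$, and the contribution of case 2, are absorbed into the term $e^{-W^{1/4}/C}$.

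{\em Proof of~\eqref{eq:Psi} for short times.} Let $r\le W^{7/4}$. If $y-y'>W/2$, then $H_r(y,y')\le Ce^{-W^{1/4}/C}$ by Lemma~\ref{lem:kernel}. Otherwise $H_r(y,y')\le C$, and
\[
\omega\le e^{Cs}W^2e^{\theta W/2}/N\le e^{Cs}N^{-1/3}.
\]
So these times contribute at most $e^{Cs}e^{-W^{1/4}/C}$ to $\Psi(y)$.

{\em Proof of~\eqref{eq:Psi} for long times.} Let $r>W^{7/4}$. By~\eqref{eq:parameters} and~\eqref{eq:omega},
\[
\omega=e^{Cs}\varepsilon\,e^{-\theta(W-y)}e^{-\theta y'}\delta(y)\,\delta(y')\,\chi(r),\qquad
\chi(r)=W^{3(d+1)/2}\,k(r)\,(1+r)^{-(d-1)/2}.
\]
We use $\min(1,\omega)\le\omega^\alpha$, estimate~\eqref{eq:kernel}, and $\sum_{y'}\delta(y')^3e^{-\alpha\theta y'}\le C$. These times then contribute at most
\[
e^{Cs}\varepsilon^\alpha e^{-\alpha\theta(W-y)}\delta(y)^2\int_{W^{7/4}}^{KT}k(r)\,\chi(r)^\alpha\,dr .
\]
It remains to bound the integral by $Cs$.

For $r\le W^2$ we have $\chi(r)^\alpha\le W^{3/4}$, by the choice of $\alpha$. Also $\int_{W^{7/4}}^{W^2}k(r)\,dr\le2W^{-7/8}$. So this range contributes at most $2$.

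For $r\ge W^2$ we have $k(r)\le W^{-3}$ and $\chi(r)\le(W^3/r)^{(d-1)/2}$. Substituting $r=W^3z$, this range contributes at most
\[
\int_0^{Ks}z^{-\alpha(d-1)/2}\,dz\le Cs,
\]
because $\alpha(d-1)/2<1/4$. This proves~\eqref{eq:Psi}.

\end{document}
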